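\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Cone}{{\mathbf C}}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}
\title[Embedded minimal surfaces with isolated singularities]{Embedded minimal surfaces with non-removable isolated singularities in smooth Riemannian three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether the regularity theory for stable minimal hypersurfaces with a small singular set has a counterpart without stability. The first case of the question concerns an embedded surface in a three-manifold with a single singular point. It goes back to Gulliver and Lawson \cite{GL}, and the expected answer is the \emph{Isolated Singularities Conjecture} of Meeks. As formulated in \cite[Conjecture 4]{MW}, the conjecture concerns a closed geodesic ball $B$ of a Riemannian three-manifold and a minimal surface, with boundary in $\partial B$, which is properly embedded in $B$ minus its center. It asserts that such a surface extends across the center as a smooth embedded surface.

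We show that the conjecture is false. In fact any closed subset of a line can be the singular set. Let $g_0$ denote the Euclidean metric, and call $\{0\}\times\R\subset\R^2\times\R$ the \emph{axis}.

\begin{theorem}\label{main}
There is a union $\Cone$ of four distinct planes through the axis with the following property. Let $K$ be a non-empty closed subset of the axis, let $k\geq1$ and let $\delta>0$. Then there exist a $C^\infty$ Riemannian metric $g$ on $\R^3$ and a smooth surface $M$, properly embedded in $\R^3\setminus K$, such that:
\begin{itemize}
\item[(a)] $\|g-g_0\|_{C^k(\R^3)}<\delta$, and $g-g_0$ vanishes to infinite order on $K$;
\item[(b)] $M$ is minimal with respect to $g$, it has locally finite area in $\R^3$, and the associated multiplicity one varifold is stationary in $(\R^3,g)$;
\item[(c)] at every point of $K$ this varifold has $\Cone$ as its unique tangent cone, so that its singular set is exactly $K$;
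\item[(d)] $M$ has infinite genus in every neighborhood of every boundary point of $K$ relative to the axis.
\end{itemize}
\end{theorem}

Taking $K$ to be a point gives the following.

\begin{theorem}\label{isolated}
There is a $C^\infty$ metric on $\R^3$ for which a closed geodesic ball $B$ centered at $0$ contains a connected minimal surface, with boundary in $\partial B$, which is properly embedded in $B\setminus\{0\}$ and does not extend smoothly across $0$.
\end{theorem}

For \emph{stable} embedded minimal hypersurfaces of dimension $n$, Schoen and Simon \cite{SS} proved that a singular set of zero $\mathcal H^{n-2}$ measure has dimension at most $n-7$. Wickramasekera observed in \cite{W1} that locally finite $\mathcal H^{n-2}$ measure suffices. He proved in \cite{W2} that it is even enough to exclude \emph{classical singularities}, near which the support consists of three or more $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary. Without stability, none of these hypotheses improves the singular set at all.

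\begin{theorem}\label{higher}
Let $n\geq2$ and $d\in[n-2,n-1]$. For some smooth metric on $\R^{n+1}$ there is a stationary integral $n$-varifold with no classical singularities whose singular set has Hausdorff dimension $d$. If $d=n-2$, the singular set may be taken to be an $(n-2)$-dimensional subspace. If $d=n-1$, it may be taken to have positive $\mathcal H^{n-1}$ measure.
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{mainsec}, and the other two theorems in Section~\ref{cor}. Our metrics are not real analytic. The conjecture for the Euclidean metric, or for analytic metrics, is not decided here.

An isolated singularity of an embedded minimal surface is removable if the surface has finite topology (Gulliver \cite{G}) or is stable \cite{GL}. For stable immersed hypersurfaces, \cite{W1} shows that necks cannot accumulate at a point with a multiplicity $2$ tangent plane; see \cite{MX} for recent progress in the immersed stable theory. Meeks and Wolf \cite{MW} proposed the classification of complete minimal surfaces with the area growth of two planes as a step towards the conjecture, and Bi \cite{B} has now obtained that classification. The closest earlier example is due to De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS}. In each dimension $n\geq3$ they construct, for a smooth metric, a stationary hypersurface which is smoothly \emph{immersed} away from one singular point, where it has a multiplicity $2$ tangent plane. The form of Theorem~\ref{main}, with an arbitrary closed set and a metric close to the Euclidean one, follows Simon's examples \cite{S} of stable hypersurfaces in high dimensions.

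The main difficulty is embeddedness. Sheets which meet at the singular point cross along curves, and every crossing has to be replaced by a row of handles modelled on Scherk's singly periodic surface. The size of the handles obeys a conservation law along the row, \eqref{conservation} below. This suggests that a row cannot shrink to a point, whatever smooth metric is used. We therefore arrange that no row reaches the singular set. Each row is a closed loop, and the loops have vastly different handle sizes.

Two observations make this possible. First, a suitable plane cuts the Jorge--Meeks trinoid \cite{JM} in a curve which comes in along one end and turns back along another (Lemma~\ref{trinoid}). Small trinoids placed along the axis thus close up two of the six curves in which four nearly concurrent planes cross. Second, a sheet which crosses a row of handles very obliquely meets it in curves which also turn back (Lemma~\ref{line}). Using this twice closes up all the remaining curves. The analytic ingredient is Proposition~\ref{desing}. It desingularizes any embedded closed curve of transverse intersection, even one crossed by other sheets, at the cost of an arbitrarily small change of metric.

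Desingularization by Scherk surfaces is due to Kapouleas \cite{K1}, \cite{K2} and Traizet \cite{T}. We do not use their existence theorems. Since the metric may change, it is enough to solve the minimal surface equation to high order in the size of the handles, and no nondegeneracy or symmetry hypothesis is needed. The solvability condition in this expansion is handled by averaging the first variation formula over a phase, an idea of Whitham \cite{Wh}.

\section{Notation and preliminaries}

The mean curvature of a surface with unit normal $\nu$ is $H=\dv\nu$.

A properly immersed surface in a three-manifold has \emph{normal crossings} if it is locally a union of at most three embedded \emph{sheets} whose normals are linearly independent at common points. The unordered pairs of distinct points of the surface with the same image then form a one-dimensional manifold. Its components, viewed as immersed curves, are the \emph{double curves}. Three arcs of double curves pass through each \emph{triple point}. A \emph{simple loop} is a double curve which is compact and embedded; it may pass through triple points, but only once through each.

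\subsection*{Correcting the metric}
Let $g$ be a metric on a three-manifold, and use it to identify symmetric $2$-tensors with endomorphisms. If $B=I+b$ is symmetric and positive definite, let $g_b$ be the metric $(\det B)^{1/2}B^{-1}$. It depends smoothly on $b$, and equals $g$ where $b=0$.

Let $\Sigma_i=\{d_i=0\}$, $1\leq i\leq m$, be sheets with $\nabla d_i\ne0$. For a set $I$ of indices, let $G_I$ be the Gram determinant of the $\nabla d_j$, $j\in I$, with $G_\emptyset=1$. For $i\notin I$, let $Z_{i,I}$ be $G_I$ times the component of $\nabla d_i$ orthogonal to these gradients. This vector is a polynomial in the gradients. Put
\begin{equation}\label{Delta}
W_i=\sum_{I\not\ni i,\ |I|\leq2}\Big(\prod_{j\notin I\cup\{i\}}d_j^2\Big)Z_{i,I},\qquad
\Delta_i=d_i^2+\sum_{I\not\ni i,\ |I|\leq2}G_{I\cup\{i\}}\prod_{j\notin I\cup\{i\}}d_j^2 .
\end{equation}
Then $W_i$ is tangent to $\Sigma_j$ for $j\neq i$, and $\Delta_i=d_i^2+W_i(d_i)$. The union of the sheets has normal crossings if and only if all the $\Delta_i$ are positive.

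\begin{lemma}\label{correct}
Suppose the $\Delta_i$ are positive. Let $h_i$ be smooth functions, and let
\begin{equation}\label{b}
b=-2\sum_i h_i\,|\nabla d_i|\,d_i\,\Delta_i^{-2}\,W_i\otimes W_i .
\end{equation}
Then, with $\nu_i=\nabla d_i/|\nabla d_i|$,
\begin{equation}\label{linear}
b\,\nu_i=0\quad\text{and}\quad \partial_{\nu_i}\big(b(\nu_i,\nu_i)\big)=-2h_i\qquad\text{on }\Sigma_i .
\end{equation}
Moreover, if $b$ is any tensor satisfying \eqref{linear} with $I+b>0$, and $h_i|_{\Sigma_i}$ is the mean curvature of $\Sigma_i$ in $g$, then $\Sigma_i$ is minimal in $g_b$.
\end{lemma}

\begin{proof}
The $i$th term of \eqref{b} vanishes on $\Sigma_i$ and has the stated normal derivative, since $W_i(d_i)=\Delta_i$ there. For $j\ne i$ the function $W_j\cdot\nu_i$ vanishes on $\Sigma_i$, so the $j$th term contributes nothing to \eqref{linear}.

Let $\omega=(\det B)^{1/4}$ be the ratio of the volume forms. Then $g_b^{-1}=\omega^{-2}B$, so the mean curvature of $\Sigma_i$ in $g_b$ is $\omega^{-1}\dv_g\big(B\nu_i/\sqrt{B(\nu_i,\nu_i)}\big)$. Since $b\nu_i=O(d_i)$, the vector field in this expression is
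$\nu_i+b\nu_i-\frac12b(\nu_i,\nu_i)\nu_i+O(d_i^2)$.
Its divergence on $\Sigma_i$ is $h_i+\frac12\partial_{\nu_i}(b(\nu_i,\nu_i))=0$.
\end{proof}

The conditions \eqref{linear} are linear. We may therefore split the mean curvature by a partition of unity, apply \eqref{b} locally, and add the results.

\subsection*{Scherk surfaces}
For $\alpha\in(0,\pi/2)$ and $Y=(Y_1,Y_2)$, let
\[
F_\alpha(Y)=\cos^2\alpha\,\cosh\frac{Y_1}{\cos\alpha}-\sin^2\alpha\,\cosh\frac{Y_2}{\sin\alpha},\qquad
S_\alpha=\{(Y,\theta):F_\alpha(Y)=\cos\theta\}.
\]
We use the following classical facts (see \cite{K1}). The surface $S_\alpha$ is embedded, minimal and of infinite genus. Away from the $\theta$-axis it consists of four \emph{wings}. Each wing is the graph of a function $\xi(R,\theta)$ over a half-plane in $\{Y_2=\pm Y_1\tan\alpha\}$, where $R$ is the distance from the axis in that half-plane. The function $\xi$ differs from a constant by $O(e^{-R})$, with all derivatives, and depends smoothly on $\alpha$. The Gauss map of the quotient by $\theta\mapsto\theta+2\pi$ is a conformal diffeomorphism onto the sphere minus the four limiting normals.

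Interchanging $Y_1$ and $Y_2$ and adding $\pi$ to $\theta$ takes $S_\alpha$ to $S_{\pi/2-\alpha}$. So the next lemma applies equally when $\alpha>\pi/4$.

\begin{lemma}\label{line}
Let $\alpha<\pi/4$. Let $\ell\subset\R^2$ be a line through $0$ which either passes through the interior of the acute sectors bounded by $\{Y_2=\pm Y_1\tan\alpha\}$, or bisects the obtuse sectors. Suppose $\alpha'$ is sufficiently close to $\alpha$, and $\Pi$ is a plane which meets the $\theta$-axis and makes a sufficiently small angle with $\ell\times\R$. Then $\Pi$ contains a line on which $\theta$ is constant and which is disjoint from $S_{\alpha'}$.
\end{lemma}

\begin{proof}
In the first case, note that $F_\alpha>0$ on the closed acute sectors. Outside a fixed compact set, lines close to $\ell$ lie in the acute sectors for $\alpha'$. By continuity on that compact set, $F_{\alpha'}>-1$ on every line close to $\ell$. Let $(0,\theta_0)\in\Pi$, and choose $\theta\in\pi+2\pi\Z$ with $|\theta-\theta_0|\leq\pi$. The section of $\Pi$ at height $\theta$ is close to $\ell$, so it misses $S_{\alpha'}$.

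In the second case $F_\alpha\leq\cos2\alpha<1$ on $\ell$, and $F_{\alpha'}<0$ far from the origin in a fixed conical neighborhood of $\ell$. So $F_{\alpha'}<1$ on lines close to $\ell$, and we take $\theta\in2\pi\Z$.
\end{proof}

\section{Desingularization along a simple loop}

Let $(\Omega,g)$ be a Riemannian manifold diffeomorphic to $\R^3$. Let $M$ be a properly immersed minimal surface in $\Omega$ with normal crossings, and let $\gamma$ be a simple loop of $M$ with triple points $p_1,\dots,p_m$, where $m\geq0$. In a thin tubular neighborhood $\mathcal U$ of $\gamma$, the surface $M$ consists of the sheets crossing along $\gamma$, together with disjoint discs $D_i\ni p_i$ transverse to $\gamma$.

\begin{proposition}\label{desing}
Let $k\geq1$ and let $\mathcal U$ be sufficiently thin. For a sequence $\e\to0$ there are smooth metrics $g_\e$ and $g_\e$-minimal surfaces $M_\e$ with normal crossings, equal to $g$ and $M$ outside a compact subset of $\mathcal U$, with the following properties.
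\begin{itemize}
\item[(a)] $g_\e\to g$ in $C^k$, and the area measures of $M_\e$ converge to that of $M$.
\item[(b)] In $\mathcal U$, $M_\e$ is the union of the discs $D_i$ and an embedded surface $\Sigma_\e$. Suitable dilations of $\Sigma_\e$ about any $p\in\gamma$ subconverge smoothly to a Scherk surface with axis $T_p\gamma$, whose wings are parallel to the tangent planes at $p$ of the two sheets through $\gamma$.
\item[(c)] At $p_i$ these dilations converge to a Scherk surface $S^{(i)}$ which is transverse to $\Pi_i=T_{p_i}D_i$. The set $\Sigma_\e\cap D_i$ consists of finitely many closed curves and two arcs. The arcs join the four branches of double curves entering $D_i$ in the same way as the two unbounded components of $S^{(i)}\cap\Pi_i$.
\end{itemize}
\end{proposition}

Thus $\gamma$ and the triple points on it disappear, and no triple point is created. The proof occupies the rest of this section.

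\subsection*{Coordinates and the linear problem}
Let $s$ be arclength on $\gamma$, extended to $\mathcal U$ by nearest point projection. Take suitable linear combinations, with coefficients depending on $s$, of the signed distances to the two sheets. This gives coordinates $(y_1,y_2,s)$, orthonormal along $\gamma$, in which the sheets are
\[
\{y_2=\pm y_1\tan\alpha(s)\},\qquad 0<\alpha(s)<\pi/2 .
\]
Since $\Omega$ is simply connected, the complement of $M$ can be colored with two colors which alternate across each sheet. Transport around $\gamma$ preserves the colors and the cyclic order of the four sectors. So $\alpha$ is well defined on $\gamma$, and $y$ is well defined up to the sign change $y\mapsto-y$, which is a symmetry of $S_\alpha$.

Let $Q$ be the corresponding bundle over $\gamma$ with fibre coordinates $(Y,\theta)\in\R^2\times(\R/2\pi\Z)$, and let
\[
\cS=\{F_{\alpha(s)}(Y)=\cos\theta\}\subset Q .
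\]
Each fibre $\cS_s$ is a Scherk surface modulo its period. Let $\nu$ be its unit normal, $\nu_\theta$ the $\theta$-component of $\nu$, and $L=\Delta+|A|^2$ its Jacobi operator.

Let $\cP_j$ be the space of smooth functions on $\cS$ which on each wing are the sum of two terms. The first, the \emph{polynomial part}, is a polynomial in $R$ of degree at most $j$ with coefficients smooth in $s$; it is zero if $j<0$. The second is $O(e^{-aR})$ for every $a<1$, together with all its derivatives in $(R,\theta,s)$.

\begin{lemma}\label{solve}
Let $j\geq1$ and $E\in\cP_{j-2}$, and suppose that $\int_{\cS_s}E\nu_\theta=0$ for every $s$. Then $Lv=E$ for some $v\in\cP_j$.
\end{lemma}

\begin{proof}
On each wing, $L$ differs from $\partial_R^2+\partial_\theta^2$ by an operator with coefficients $O(e^{-R})$. By the Fredholm theory on cylindrical ends \cite{LM}, for $0<a<1$ the map $L:e^{aR}H^{l+2}\to e^{aR}H^l$ is Fredholm. Its range is the annihilator of the Jacobi fields in $e^{-aR}L^2$.

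Under the Gauss map, such a Jacobi field becomes a bounded solution of $(\Delta_{S^2}+2)f=0$ on the punctured sphere. It extends across the punctures, and so is a linear function of $\nu$. As it vanishes at the four limiting normals, it is a multiple of $\nu_\theta$.

Hence $(v,t)\mapsto Lv+t\nu_\theta$ is onto. Locally in $s$, identify the fibres by diffeomorphisms which preserve $(R,\theta)$ on the wings. The surjections then have right inverses depending smoothly on $s$, and $t=0$ for the given $E$. A partition of unity in $s$ yields a smooth solution $v$ on $\cS$, all of whose derivatives are $O(e^{aR})$.

On a wing, $(\partial_R^2+\partial_\theta^2)v=E+O(e^{-(1-a)R})$. Expand in a Fourier series in $\theta$. The exponentially growing solutions are excluded since $a<1$. So $v=p+O(e^{-(1-a)R})$, where $p_{RR}$ is the polynomial part of $E$. Now $v$ has polynomial growth, and repeating the argument gives every rate of decay less than $1$. Differentiating the equation gives the same conclusion for the derivatives.
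\end{proof}

\subsection*{The approximate surfaces}
Choose a vector field $\sigma$ along $\cS$, tangent to the fibres of $Q$, such that $\sigma\cdot\nu>0$ and $\sigma$ equals the limiting value of $\nu$ far out on each wing. Consider finite sums
\begin{equation}\label{ansatz}
v=\sum_{j\geq1}\e^jv_j,\quad v_j\in\cP_j,\qquad\quad
\lambda=\sum_{j\geq0}\e^j\lambda_j(s),\quad\lambda_0>0 ,
\end{equation}
with $\lambda_j$ smooth on $\gamma$, and let $\varphi=\int ds/\lambda$. For $c\in\R/2\pi\Z$, intersect the hypersurface $\{p+v(p)\sigma(p):p\in\cS\}$ with $\{\theta=\varphi(s)/\e+c\}$, and map the result to $\mathcal U$ by $y=\e\lambda Y$. For the moment we do this over an interval of $\gamma$.

Near a half-sheet, rotate $y$ to coordinates $(r,n)$ in which the half-sheet is $\{n=0,\ r\geq0\}$. The corresponding wing is then the graph
\begin{equation}\label{wing}
n=u(r,s)=\e\lambda\,\Xi\Big(\frac r{\e\lambda},\frac\varphi\e+c,s\Big),\qquad\Xi=\xi+v .
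\end{equation}
Fix a small $r_0$. Multiply $u$ by a cut-off function $\chi(r)$ which is $1$ for $r\leq r_0/2$ and $0$ for $r\geq r_0$. Call the resulting surface $\Sigma^c$.

Since $v_j\in\cP_j$, for small $\e$ we have $|u|\leq C\e$ and
\begin{equation}\label{wingbound}
|D^lu|\leq C_l\big(\e^{1-l}e^{-R/2}+\e\big),\qquad l\geq1,\quad R=r/(\e\lambda).
\end{equation}
Near any point of $\gamma$, the dilation of $\Sigma^c$ by $(\e\lambda)^{-1}$ is smoothly close on compact sets to a translate of $S_{\alpha(s)}$ along its axis. Hence $\Sigma^c$ is embedded for small $\e$.

Let $H$ be the mean curvature of $\Sigma^c$ in $g$. As $c$ varies, $\hat H=\e\lambda H$ becomes a function of $\e$ and of a point of $\cS$. Write $\varrho=\e+\dist(\cdot,\gamma)$.

\begin{lemma}\label{expand}
The function $\hat H$ is smooth up to $\e=0$. Its Taylor series has the form $\sum_{j\geq1}\e^jE_j$ with $E_j\in\cP_{j-2}$. Moreover:
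\begin{itemize}
\item[(a)] For $j\geq1$, adding $\e^jv_j$ to $v$ changes $\hat H$ by $-\e^jL(v_j\,\sigma\cdot\nu)+O(\e^{j+1})$. Adding $\e^j\lambda_j$ to $\lambda$ changes it by $O(\e^{j+1})$.
\item[(b)] If $E_1=\dots=E_N=0$, then for $l<N$,
\begin{align}
|\nabla^lH|&\leq C\e^{-1-l}\varrho^{N+1}&&\text{where }\varrho\leq2\sqrt\e,\label{inner}\\
|\nabla^lH|&\leq C\e\,\varrho^{N-1-l}&&\text{where }\varrho\geq\sqrt\e.\label{outer}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
The hypersurfaces $\{\theta=\varphi/\e+c\}$ have the tangent frame $\partial_{Y_1}$, $\partial_{Y_2}$, $\partial_\theta+\e\lambda\partial_s$. In this frame the pull-back of $(\e\lambda)^{-2}g$ is a smooth function of $(\e Y,s,\lambda,\lambda')$, equal to the identity when $\e Y=0$. So $\hat H$ is smooth up to $\e=0$, and $\lambda$ enters it only through terms carrying a factor $\e$. When $\e=0$, the operator taking $v$ to $\hat H$ is the Euclidean mean curvature operator in the fibres. This gives $E_0=0$ and (a).

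On a wing,
\[
u_r=\Xi_R,\qquad u_s=\Xi_\theta+\e\lambda\Xi_s+\e\lambda'(\Xi-R\,\Xi_R),
\]
and there are similar formulae for $\e\lambda D^2u$. So, where $\chi=1$, $\hat H$ is a smooth function of $\e$, $\e R$, $s$ and the derivatives of $\Xi$ of order at most $2$. It follows that each $E_j$ is a polynomial in $R$ plus an exponentially decaying term. The polynomial is obtained by replacing $\Xi$ by its polynomial part.

After this replacement, the degree bounds in \eqref{ansatz} show that $\chi u=\e\,U(\e,r,s)$, with $U$ smooth up to $\e=r=0$. The half-sheet $\{n=0\}$ is minimal. So the graph of $\e U$ has mean curvature $\e\,h(\e,r,s)$ with $h$ smooth. The polynomial part of $E_j$ is the coefficient of $\e^j$ in $\e^2\lambda\,h(\e,\e\lambda R,s)$, which has degree at most $j-2$.

We turn to (b). While $\e R$ is bounded, each $\e$-derivative of $\hat H$, or of a derivative of $\hat H$ along $\cS$, costs at most a factor $C(1+R)$. By Taylor's formula, $\hat H$ and its derivatives along $\cS$ are $O(\varrho^{N+1})$. This gives \eqref{inner}. The vanishing of the polynomial parts of $E_1,\dots,E_N$ shows that $h$ vanishes to order $N-1$ at $\e=r=0$. Where $\varrho\geq\sqrt\e$, the difference $H-\e h$ and its derivatives are smaller than any power of $\e$. This gives \eqref{outer}.
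\end{proof}

\begin{lemma}\label{formal}
For every $N$ there are $v$ and $\lambda$ as in \eqref{ansatz} with $E_1=\dots=E_N=0$.
\end{lemma}

\begin{proof}
Let $\psi(s)$ be smooth and supported in a short interval. Let $\mathbf n$ be the unit normal of $\Sigma^c$, and $V$ its normal velocity as $c$ varies. The function $c\mapsto\int_{\Sigma^c}\psi$ is periodic, so the first variation formula gives
\[
\int_0^{2\pi}\!\!\int_{\Sigma^c}\big(\psi H+\psi'\,\partial_{\mathbf n}s\big)V\,dA\,dc=0 .
\]
We write this as an integral over $\cS$. We have
\[
V=-\e\lambda(\nu_\theta+O(\e)),\qquad\partial_{\mathbf n}s=\nu_\theta+O(\e),\qquad
dA\,dc=\e\lambda(1+O(\e))\,dA_{\cS_s}\,ds .
\]
On the wings $V$ contains the factor $\Xi_\theta$, which decays exponentially in $R$. So the integrals over the fibres have asymptotic expansions to all orders in $\e$, and the cut-off does not affect them. Dividing by $-\e$, we obtain
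\begin{equation}\label{conservation}
\int(\psi\,G+\e\,\psi'J)\,ds=0,
\end{equation}
where
\[
G=\lambda\int_{\cS_s}\hat H\,(\nu_\theta+O(\e)),\qquad
J=\lambda^2\big(\kappa+O(\e)\big),\qquad\kappa(s)=\int_{\cS_s}\nu_\theta^2>0 .
\]
As in Lemma~\ref{expand}, $\lambda$ enters $J/\lambda^2$ only through terms carrying a factor $\e$. Hence, for $j\geq1$, adding $\e^j\lambda_j$ to $\lambda$ changes $J$ by $2\e^j\kappa\lambda_0\lambda_j+O(\e^{j+1})$. Adding $\e^jv_j$ to $v$ changes $J$ by $O(\e^j)$. The coefficients of $J$ are smooth functions on all of $\gamma$, since they involve $\lambda$ but not $\varphi$.

We now arrange, by induction on $j$, that
\[
E_1=\dots=E_j=0\qquad\text{and}\qquad J=1+O(\e^{j+1}).
\]
For $j=0$ take $v=0$ and $\lambda_0=\kappa^{-1/2}$. Suppose the statement holds for $j$. Then the coefficient of $\e^j$ in $J$ is constant. So the coefficient of $\e^{j+1}$ in \eqref{conservation} shows that $\int_{\cS_s}E_{j+1}\nu_\theta=0$ for every $s$. By Lemma~\ref{solve} there is $v_{j+1}\in\cP_{j+1}$ with $L(v_{j+1}\,\sigma\cdot\nu)=E_{j+1}$. Adding $\e^{j+1}v_{j+1}$ to $v$ removes $E_{j+1}$. We then choose $\lambda_{j+1}$ to remove the coefficient of $\e^{j+1}$ in $J$. This does not change $E_1,\dots,E_{j+1}$.
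\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{desing}]
Apply Lemma~\ref{formal} with $N=2k+2$. The quantity $\e^{-1}\int_\gamma ds/\lambda$ is continuous in $\e$ and tends to infinity. So it lies in $2\pi\Z$ for a sequence $\e\to0$. For these $\e$ the surfaces $\Sigma^c$ close up around $\gamma$.

Pass to a subsequence along which $\varphi(p_i)/\e\to\theta_i$ modulo $2\pi$ for each $i$. After dilation about $p_i$ and a translation in $\theta$, the surface $\Sigma^c$ converges to $S_{\alpha(p_i)}$, and $D_i$ converges to the plane through $(0,\theta_i+c)$ parallel to $\Pi_i$. As $c$ varies these planes foliate $\R^3$. By Sard's theorem we can fix $c$ so that the limits are transverse for every $i$. Put $\Sigma_\e=\Sigma^c$, and let $M_\e$ be obtained from $M$ by substituting $\Sigma_\e$ for the sheets through $\gamma$.

Let $R_0$ be large. By \eqref{wingbound}, the part $R\geq R_0$ of each wing is $C^1$ close to its half-sheet. So it meets $D_i$ in a single arc, at an angle bounded away from zero. The rest of $\Sigma_\e\cap D_i$ is described by the smooth convergence just noted. This proves (b) and (c). The convergence of the area measures follows from the same description.

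It remains to correct the metric. By \eqref{wingbound} and the transversality, there is $c_0>0$, independent of $\e$, with the following property. For each $q$ in the modified region, $M_\e$ has at most two sheets in the ball of radius $c_0\varrho(q)$ about $q$. After this ball is dilated to unit size, the sheets have defining functions with uniformly bounded derivatives of each order, for which $|\nabla d_i|$ and $\Delta_i$ are uniformly positive.

Take a partition of unity subordinate to a cover by such balls with bounded overlap, and apply Lemma~\ref{correct} in each. We obtain a smooth tensor $b$, compactly supported in $\mathcal U$, which satisfies \eqref{linear} on every sheet of $M_\e$, with $h_i$ the mean curvature of that sheet. By scaling, \eqref{inner} and \eqref{outer},
\[
\|b\|_{C^k}\leq C\sup_{\Sigma_\e}\sum_{l=0}^k\varrho^{1+l-k}|\nabla^lH|\leq C\big(\e^{N/2-k}+\e\big)\leq C\e .
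\]
The metrics $g_\e=g_b$ have the required properties.
\end{proof}

\section{A plane section of the trinoid}

From now on we write points of $\R^3$ as $(x,z)$, with $x\in\R^2$ viewed as a complex number, and we call $z$ the height. For a small $\eta>0$, let
\[
n_1=1,\quad n_2=e^{2\pi i/3},\quad n_3=e^{-2\pi i/3},\quad n_4=e^{-i\eta},\qquad P_l=\{x\cdot n_l=0\}.
\]

The upper half of the Jorge--Meeks trinoid $T$ is parametrized over the unit disc by
\begin{equation}\label{JM}
x(\zeta)=\int_0^\zeta\frac{dt}{(1-t^3)^2}-\overline{\int_0^\zeta\frac{t^4\,dt}{(1-t^3)^2}},\qquad
z(\zeta)=\frac13\operatorname{Re}\frac{1+\zeta^3}{1-\zeta^3}.
\end{equation}
Its normal has stereographic coordinate $\zeta^2$, up to an isometry of the plane fixing $0$. On the unit circle minus the cube roots of unity, $z=0$ and the normal is horizontal. Reflection in $\{z=0\}$ therefore gives a properly immersed minimal sphere $T$ with three ends. The ends are embedded, because the differentials in \eqref{JM} have double poles.

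The map $\zeta\mapsto x(\zeta)$ is a local diffeomorphism of the open disc, and its differential at $0$ is the identity. It commutes with conjugation and with rotation by $2\pi/3$. On the real axis, $x'=(1-\zeta^4)(1-\zeta^3)^{-2}>0$. So it preserves the argument on each ray $\arg\zeta\in\frac\pi3\Z$. Letting $\zeta\to1$ along the real axis, we see that the ends are catenoidal. The end at $\zeta=n_l$, which we call end $l$, is a graph
\begin{equation}\label{end}
x\cdot n_l=\tfrac49\log|y|+O(1),\qquad y\in P_l,\quad|y|\to\infty,
\end{equation}
whose derivatives of order $j\geq1$ are $O(|y|^{-j})$.

\begin{lemma}\label{trinoid}
For almost every sufficiently small $\eta>0$, the surface $T\cup P_4$ has normal crossings. One of its double curves is an embedded arc $\Gamma^+\subset T\cap P_4\cap\{z>0\}$ which tends to infinity upwards along ends $2$ and $3$. Every triple point lies on $\Gamma^+$ or on its mirror image $\Gamma^-\subset\{z<0\}$.
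\end{lemma}

\begin{proof}
\emph{The section at height zero.} On the unit circle,
\begin{equation}\label{equator}
\frac d{d\vartheta}\,x(e^{i\vartheta})=\frac{-i\,e^{-2i\vartheta}}{2\sin^2(3\vartheta/2)} .
\end{equation}
Consider the arc $0<\vartheta<2\pi/3$. Its midpoint is mapped to $a\,e^{i\pi/3}$, where
\[
a=\int_0^1\frac{1-t^4}{(1+t^3)^2}\,dt>\int_0^1(1-t)\,dt=\frac12 .
\]
By \eqref{equator}, $\operatorname{Re}x$ attains its minimum on this arc at $\vartheta=\pi/2$. Since $2\sin^2(3\vartheta/2)\geq1$ on $[\pi/3,\pi/2]$, the minimum is at least
\begin{equation}\label{min}
\frac a2-\int_{\pi/3}^{\pi/2}\sin2\vartheta\,d\vartheta=\frac a2-\frac14>0 .
\end{equation}
By symmetry the image of the arc lies in the sector $\pi/6<\arg x<\pi/2$. The images of the other two arcs lie in the rotations of this sector by $\pm2\pi/3$. In particular the three images are disjoint.

\emph{The self-intersections of $T$ are transverse.} On the arc above write $\vartheta=\pi/3+\phi$. By \eqref{equator}, the component of $x$ along $e^{i\pi/3}$ is even in $\phi$ and strictly increasing in $|\phi|$. So a self-intersection can occur only at a pair $\pm\phi$. The tangents at such a pair are parallel only if $|\phi|=\pi/4$. The other component of $x$ is strictly monotone on $[-\pi/4,\pi/4]$, so that pair is not a self-intersection.

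A tangential self-intersection in $\{z>0\}$ would occur at a pair $\pm\zeta\neq0$, by the formula for the normal. Equality of the heights gives $\operatorname{Re}\zeta^3=0$. By symmetry we may take $\zeta=it$ with $0<t<1$. But
\[
x(it)-x(-it)=2i\int_0^t\frac{(1+\tau^4)(1-\tau^6)}{(1+\tau^6)^2}\,d\tau\neq0 .
\]

The surface $T$ has density $3$ at infinity and is not a cone. By the monotonicity formula, no point has three preimages. The rotational symmetry then shows that no double point of $T$ lies on the axis, since the two fixed points of the rotation have different heights. Apply Sard's theorem to $\arg x$ on the double curves of $T$. It shows that $P_4$ is transverse to these curves for almost every $\eta$.

\emph{The section by $P_4$.} Let $h=x\cdot n_4$, a harmonic function of $\zeta$. The line $\{x\cdot n_4=0\}$ has the directions $\pi/2-\eta$ and $3\pi/2-\eta$, so it meets only the first of the three sectors. On the corresponding arc,
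\[
\frac{dh}{d\vartheta}=-\frac{\sin(2\vartheta-\eta)}{2\sin^2(3\vartheta/2)} .
\]
So $h$ increases from $-\infty$ on $(0,\eta/2)$, decreases until $\vartheta=(\pi+\eta)/2$, and then increases. For small $\eta$ the local minimum is positive, by \eqref{min}. Hence $h$ has exactly one zero on the punctured unit circle. This zero is simple and has $0<\vartheta<\eta/2$. In the open disc $h$ has no critical point, because $x$ is a local diffeomorphism. Thus $P_4$ is transverse to $T$, and $T\cup P_4$ has normal crossings.

By the maximum principle, the zero set of $h$ in the disc contains no closed curve. Exactly one branch of it tends to the zero on the circle. By \eqref{end}, exactly one branch tends to each of the three punctures, and $z\to+\infty$ along it. So the zero set consists of two arcs. Each is embedded in $\R^3$, because $x$ maps it locally injectively, and hence monotonically, into a line.

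The arc through $\zeta=0$ enters the sectors $\pi/3<\arg\zeta<2\pi/3$ and $4\pi/3<\arg\zeta<5\pi/3$. Apart from the origin, $h$ has no zero on the boundaries of these sectors. So this arc ends at the punctures $n_2$ and $n_3$, and we call its image $\Gamma^+$. The other arc and its mirror image form one embedded curve. The section $T\cap P_4$ therefore consists of three embedded curves, two of which are $\Gamma^\pm$. A triple point lies on two of the three curves, and so on $\Gamma^+$ or $\Gamma^-$.
\end{proof}

We fix such an $\eta<\pi/12$, and put $\Cone=P_1\cup P_2\cup P_3\cup P_4$.

\section{An immersed minimal surface close to $\Cone$}

Identify $K$ with a subset of $\R$. Let $\omega:\R\setminus K\to(0,1)$ be smooth with $\omega(z)\leq\dist(z,K)^2$, and put
\[
U=\{(x,z):z\notin K,\ |x|<\omega(z)\}.
\]
Let $\mu:U\to(0,1)$ be continuous. Call a tensor \emph{$\mu$-small} if it vanishes outside $U$ and if, at each $p\in U$, its derivatives of order at most $1/\mu(p)$ are bounded by $\mu(p)$. On a compact subset of $U$ this involves only finitely many derivatives.

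Fix a component $I$ of $\R\setminus K$, and let $\Omega=\R^2\times I$. Divide $I$ into intervals $I_j=[z_j,z_{j+1}]$, $j\in\Z$, with $|I_j|\leq\dist(I_j,K)$. Let
\[
U_j=\{z\in I_j,\ |x|\leq\omega(z)\}.
\]
Choose $r_j>0$ so that the closed balls of radius $4r_j$ about the points $(0,z_j)$ are disjoint and lie in $U$. Let $B_j$ be the concentric ball of radius $r_j$.

\begin{proposition}\label{immersed}
Let $\tau>0$. There are a metric $g_1$ on $\Omega$, with $g_1-g_0$ $\mu$-small, and a properly immersed $g_1$-minimal surface $M_1\subset\Omega$ with normal crossings, equal to $\Cone$ outside $U$, such that for all $j$:
\begin{itemize}
\item[(a)] In $B_j$, $M_1$ coincides with $(0,z_j)+f_j(T\cup P_4)$ for a small $f_j>0$.
\item[(b)] Outside the balls, $M_1$ consists of four sheets $\Sigma_1,\dots,\Sigma_4$. The tangent planes of $\Sigma_l$ make an angle less than $\tau$ with $P_l$. Between $B_j$ and $B_{j+1}$, the sheets $\Sigma_l$ and $\Sigma_m$ meet in a single arc $\gamma_{lm}$, along which $z$ is monotone.
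\item[(c)] There are exactly six triple points between $B_j$ and $B_{j+1}$. In order of height, the sheets through them are
\[
124,\quad134,\quad123,\quad123,\quad134,\quad124 .
\]
\item[(d)] The area of $M_1\cap U_j$ is less than $9\int_{I_j}\omega$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The cross-sections.} Put $q_2=q_3=1$ and $q_4=0$, and consider the lines $\ell_l=\{x\cdot n_l=q_l\}$ in $\R^2$. The points $\ell_2\cap\ell_4$, $\ell_3\cap\ell_4$ and $\ell_2\cap\ell_3$ have the real parts
\begin{equation}\label{values}
\frac{\sin\eta}{\cos(\pi/6+\eta)}\ >\ -\frac{\sin\eta}{\cos(\pi/6-\eta)}\ >\ -2 ,
\end{equation}
all of which are less than $1$. Choose compact intervals $I_j'\subset(z_j+4r_j,z_{j+1}-4r_{j+1})$. Let $q_1(z)$ be smooth and equal to $1$ outside the $I_j'$. In each $I_j'$ let it decrease to $-3$ and increase back to $1$, with non-zero derivative at the values \eqref{values}. Then the four lines are never all concurrent. Three of them are concurrent at exactly six heights in $I_j'$, in the order listed in (c).

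Let $\{\beta_j\}$ be a locally finite partition of unity on $I$, with compact supports, such that $\beta_j=1$ near $[z_j-4r_j,z_j+4r_j]\cup I_j'$. Given small parameters $f_j>0$, put
\[
e_j=\tfrac49f_j\log(1/f_j),\qquad e(z)=\sum_je_j\beta_j(z).
\]
On a compact subinterval of $I$ the construction below involves only finitely many $f_j$. We write $o(1)$ for quantities which tend to zero there as these parameters tend to zero, whatever their ratios. Constants may depend on the subinterval, but not on the $f_j$.

\emph{The sheets.} Let $(t,z)$ be orthonormal coordinates on $P_l$. Let $\chi$ be a cut-off function which equals $1$ near $0$ and is supported in $(-\frac12,\frac12)$. Start with the function $\chi(t/\omega(z))\,e(z)\,q_l(z)$. For $l\leq3$, use fixed cut-off functions to interpolate between this function and the graph function of end $l$ of $(0,z_j)+f_jT$. Do so in such a way that the result equals the former at distance at least $3r_j$ from $(0,z_j)$, and the latter at distances between $r_j/2$ and $2r_j$. Cut it off to zero further in, and call the result $u_l^0$. Put $u^0_4=0$. By \eqref{end}, $u_l^0=o(1)$ in every $C^k$, and
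\begin{equation}\label{position}
u_l^0(0,z)=e(z)\big(q_l(z)+o(1)\big)\qquad\text{if }|z-z_j|\geq r_j/2\text{ for all }j .
\end{equation}

There is a unique formal power series in $t$ which solves the minimal surface equation and has the same Cauchy data as $u_l^0$ on $\{t=0\}$. It differs from the Taylor series of $u_l^0$ by $\sum_{m\geq2}a_m(z)t^m$. The $a_m$ vanish for $r_j/2\leq|z-z_j|\leq2r_j$, and we redefine them to be zero for $|z-z_j|<r_j/2$. Each $a_m$ is bounded, and is $o(1)$, in every $C^k$. As in Borel's lemma, set
\[
u_l=u_l^0+\sum_j\beta_j(z)\sum_{m\geq2}a_m(z)\,t^m\chi(t/\delta_{j,m}).
\]
Here the $\delta_{j,m}$ are independent of the parameters. They are chosen so small that the terms are supported in $U$ and the series converges in every $C^k$, uniformly in the parameters. Then $u_l=o(1)$ in every $C^k$.

Let $d_l=x\cdot n_l-u_l(t,z)$ and $\Sigma_l=\{d_l=0\}$. Define $M_1$ by (a) in the balls $B_j$, and as $\bigcup_l\Sigma_l$ outside them. The two definitions agree near $\partial B_j$. The Euclidean mean curvature of $M_1$ on $\Sigma_l$ is a function $H_l(t,z)$ with three properties: it vanishes within distance $2r_j$ of each $(0,z_j)$, it vanishes to infinite order on $\{t=0\}$, and it is $o(1)$ in every $C^k$. Extend it to be constant in the direction $n_l$, and multiply by a fixed cut-off function supported in $U$. This gives an extension $h_l$ which vanishes near the balls $B_j$ and satisfies
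\begin{equation}\label{flat}
|D^kh_l|\leq o(1)\,|x|^N\qquad\text{for all }k\text{ and }N .
\end{equation}

\emph{Quantitative transversality.} We claim that, outside the balls, the functions in \eqref{Delta} satisfy
\begin{equation}\label{loj}
\Delta_l\geq c\,(|x|+e(z))^6\qquad\text{for }|x|\leq1 .
\end{equation}
By \eqref{position}, $d_l=x\cdot n_l-e\,q_l+o(1)(|x|+e)$ there. Let $\Lambda$ be the set of indices $m$ with $|d_m|<c'(|x|+e)$ at the given point, where $c'$ is small. If $l\notin\Lambda$, the term $d_l^2$ gives \eqref{loj}. If $l\in\Lambda$ and $|\Lambda|\leq2$, the term of $\Delta_l$ containing $G_\Lambda$ gives it, because no two of the $n_m$ are parallel.

For small $c'$ the only other possibility is that $|\Lambda|=3$, $|x|\leq Ce$, and $z$ is close to one of the six heights in some $I_j'$. There $e=e_j$ is constant, and $u_m$ has Cauchy data $(e\,q_m,0)$. Since $u_m=o(1)$ in $C^2$, it follows that
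\begin{equation}\label{gradient}
\nabla d_m=(n_m,-e\,q_m')+o(e).
\end{equation}
The set $\Lambda$ contains $1$. Also $q_1'\neq0$ there, while the other $q_m$ are constant. Hence $G_\Lambda\geq c\,e^2$, which proves \eqref{loj}.

It follows from \eqref{loj} and Lemma~\ref{trinoid} that $M_1$ has normal crossings. Part (b) holds because the $u_l$ are small in $C^1$. Over $I_j'$, the functions $d_m/e$ converge in $C^1$, in the variables $(x/e,z)$, to $(x/e)\cdot n_m-q_m(z)$. This gives (c). The area of $M_1\cap U_j$ tends to that of $\Cone\cap U_j$, which is $8\int_{I_j}\omega$.

Finally, define $b$ by \eqref{b} outside the balls and by zero in them. It is smooth. By \eqref{flat} and \eqref{loj}, $b=o(1)$ in every $C^k$. By Lemma~\ref{correct}, $M_1$ is minimal for $g_1=(g_0)_b$. Each $U_j$ imposes a smallness condition on finitely many parameters, and each parameter is subject to finitely many such conditions. So the $f_j$ can be chosen to satisfy all of them.
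\end{proof}

\section{Proof of the main theorem}\label{mainsec}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Choose $\mu$ so that $\mu(p)\leq\dist(p,\R^3\setminus U)$ and $\sup\mu$ is small. Let $\tau$ be small. For each component $I$ of $\R\setminus K$, start from the pair $(M_1,g_1)$ of Proposition~\ref{immersed}.

We modify it in three steps. In each step we apply Proposition~\ref{desing} to a locally finite family of disjoint simple loops, using disjoint thin tubes compactly contained in $U$. For each loop we take the order of differentiability so large, and $\e$ so small, that the change of metric is $\mu$-small and the strict inequalities of Proposition~\ref{immersed}(d) persist.

At a triple point outside the balls, all three sheets are nearly vertical, and so are the double curves. Suppose one of these curves is desingularized. Of the four branches of the other two curves, two point upwards and two point downwards. We say that these curves \emph{turn back} if the two upward branches become joined to each other, and likewise the two downward branches.

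By Proposition~\ref{desing}(c), the curves turn back whenever $\Pi_i$ contains a line perpendicular to the axis of $S^{(i)}$ and disjoint from $S^{(i)}$. Indeed, such a line separates the upward ends of $S^{(i)}\cap\Pi_i$ from the downward ones. Now the horizontal traces of $P_1,P_2,P_3,P_4$ have the directions
\[
\pi/2,\qquad\pi/6,\qquad5\pi/6,\qquad\pi/2-\eta .
\]
So $P_1$ passes through the interior of the acute wedges between $P_3$ and $P_4$, and $P_2$ bisects the obtuse wedges between $P_1$ and $P_3$. If $\tau$ and $\sup\mu$ are small enough, Lemma~\ref{line} gives the following two facts.
\begin{itemize}
\item[(i)] If $\gamma_{34}$ is desingularized, then $\gamma_{13}$ and $\gamma_{14}$ turn back at each triple point $134$.
\item[(ii)] If $\gamma_{13}$ is desingularized, then $\gamma_{12}$ and $\gamma_{23}$ turn back at each triple point $123$.
\end{itemize}

\emph{Step 1.} By Lemma~\ref{trinoid}, the arcs $\gamma_{24}$ and $\gamma_{34}$ between $B_j$ and $B_{j+1}$ are joined by the copy of $\Gamma^+$ in $B_j$ and by the copy of $\Gamma^-$ in $B_{j+1}$. There is no triple point $234$. So these four pieces form a simple loop $L_j$, and the loops $L_j$ are disjoint. We desingularize all of them.

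This removes the triple points in the balls, by Lemma~\ref{trinoid}, and those of types $124$ and $134$. The only triple points left are the two of type $123$ over each $I_j$. Near these points nothing has changed.

\emph{Step 2.} By (i), the parts of $\gamma_{13}$ and $\gamma_{14}$ between the two former triple points $134$ over $I_j$ are now joined at both ends. They form a closed double curve $L_j'$. It passes once, along $\gamma_{13}$, through each of the two triple points $123$. So the $L_j'$ are disjoint simple loops, and we desingularize all of them. The resulting surface has no triple points. Its double curves are therefore embedded and mutually disjoint.

We claim that they are also compact. Consider a thin horizontal slab about the lower triple point $123$ over $I_j$; we take the tubes in Steps 1 and 2 much thinner than this slab. The double set of $M_1$ in the slab consisted of the six arcs $\gamma_{lm}$. Of these, $\gamma_{24}$, $\gamma_{34}$, $\gamma_{13}$ and $\gamma_{14}$ have been removed. By (ii), $\gamma_{12}$ and $\gamma_{23}$ turn back. So no double curve crosses the slab. There is such a slab for every $j$, and the double set is closed in $\Omega$ and contained in $U$. This proves the claim.

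\emph{Step 3.} The remaining double curves form a locally finite family of disjoint simple loops without triple points. We desingularize all of them. The result is a properly embedded minimal surface in $\Omega$.

\medskip
Carry out these steps for every $I$. Let $g$ and $M$ be the resulting metric and surface in $U$. Outside $U$, let $g=g_0$ and $M=\Cone\setminus K$. The tensor $g-g_0$ is a sum of four $\mu$-small tensors. So each of its derivatives is $O(\dist(\cdot,\R^3\setminus U))$ near $\partial U$. Thus $g$ is smooth on $\R^3$, and (a) holds if $\sup\mu$ is small enough. The closure of $U$ meets $\{z\in K\}$ only in points of $K$. Hence $M$ is minimal and properly embedded in $\R^3\setminus K$.

Let $p\in K$. If $U_j$ meets the ball $B_r(p)$, then $I_j$ lies within distance $2r$ of $p$. The area bounds on the sets $U_j$, and the inequality $\omega\leq\dist(\cdot,K)^2$, therefore give
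\[
\operatorname{area}\big(M\cap U\cap B_r(p)\big)\leq Cr^3 .
\]
The same bound holds for $\Cone$, and $M$ agrees with $\Cone$ outside $U\cup K$. So $M$ has locally finite area in $\R^3$, and its dilations about $p$ converge to $\Cone$ as varifolds. This proves (c).

Next we prove stationarity across $K$. For a compactly supported Lipschitz vector field $X$ and a component $I$, let
\[
\mathcal D_I(X)=\int_{M\cap U\cap\{z\in I\}}\dv_MX\,dA_g-\int_{\Cone\cap U\cap\{z\in I\}}\dv_\Cone X\,dA_{g_0},
\]
where each divergence is taken in the corresponding metric. The cone $\Cone$ is stationary for $g_0$. So the first variation of $M$ along $X$ is the absolutely convergent sum $\sum_I\mathcal D_I(X)$. If $X$ has compact support in $\{z\in I\}$, then $\mathcal D_I(X)=0$, since both surfaces are minimal there.

Let $\psi_j(z)$ equal $1$ on $[z_{-j+1},z_j]$, vanish outside $[z_{-j},z_{j+1}]$, and be linear on $I_{-j}$ and $I_j$. For general $X$ we then have $\mathcal D_I(\psi_jX)=0$. By the area bounds, the terms containing $\psi_j'$ are at most
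\[
C\sup_{I_j}\omega\,\sup_{U_j}|X|+C\sup_{I_{-j}}\omega\,\sup_{U_{-j}}|X| .
\]
This tends to zero as $j\to\infty$, because $\omega\to0$ at a finite endpoint of $I$ and $X$ has compact support. Hence $\mathcal D_I(X)=0$, which proves (b).

Finally, for each $j$, Step 3 was applied to at least one loop passing over $I_j$. By Proposition~\ref{desing}(b), if $\e$ is small then $M$ contains there a diffeomorphic copy of a large compact piece of a Scherk surface. Such a piece has positive genus. Infinitely many disjoint pieces of this kind accumulate at each finite endpoint of each $I$, and hence at each boundary point of $K$. This proves (d).
\end{proof}

\section{Some corollaries}\label{cor}

\begin{proof}[\bf Proof of Theorem~\ref{isolated}]
Apply Theorem~\ref{main} with $K=\{0\}$. Let $B$ be a small closed geodesic ball about $0$ on which the squared distance from $0$ is strictly convex, and whose boundary is transverse to $M$. By the maximum principle every component of $M\cap B$ reaches $\partial B$, so there are finitely many components.

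Suppose that each of them extended to a smooth compact embedded surface in $B$. The tangent cone at $0$ consists of four distinct planes, so two of the extensions would meet transversely at $0$. They would then meet along a curve, which is impossible because $M$ is embedded. So some component does not extend.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{higher}]
Let $K$ be a non-empty, compact, totally disconnected subset of the axis, of Hausdorff dimension $d-n+2$. Take a point if $d=n-2$, and a Cantor set of positive length if $d=n-1$. Let $g$ and $M$ be given by Theorem~\ref{main}. The varifold of $M\times\R^{n-2}$ is stationary for the product metric, and its singular set is $K\times\R^{n-2}$. Near a classical singularity the singular set would contain an $(n-1)$-dimensional submanifold, and $K\times\R^{n-2}$ contains none.
\end{proof}

\begin{thebibliography}{DHLS}

\bibitem[B]{B} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.

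\bibitem[DHLS]{DHLS} C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor, \emph{Stationary varifolds with singularities II}, arXiv:2609.20647.

\bibitem[G]{G} R. Gulliver, \emph{Removability of singular points on surfaces of bounded mean curvature}, J. Differential Geom. 11 (1976).

\bibitem[GL]{GL} R. Gulliver and H. B. Lawson, \emph{The structure of stable minimal hypersurfaces near a singularity}, Proc. Sympos. Pure Math. 44 (1986).

\bibitem[JM]{JM} L. P. Jorge and W. H. Meeks III, \emph{The topology of complete minimal surfaces of finite total Gaussian curvature}, Topology 22 (1983).

\bibitem[K1]{K1} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. 47 (1997).

\bibitem[K2]{K2} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, in Surveys in Geometric Analysis and Relativity, Adv. Lect. Math. 20 (2011).

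\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).

\bibitem[MW]{MW} W. H. Meeks III and M. Wolf, \emph{Minimal surfaces with the area growth of two planes; the case of infinite symmetry}, J. Amer. Math. Soc. 20 (2007); numbering as in arXiv:math/0501110.

\bibitem[MX]{MX} P. Minter and Z. Xiao, \emph{An optimal regularity theory for immersed stable minimal hypersurfaces with small singular set}, arXiv:2605.05041.

\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[S]{S} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).

\bibitem[T]{T} M. Traizet, \emph{Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier 46 (1996).

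\bibitem[Wh]{Wh} G. B. Whitham, \emph{Two-timing, variational principles and waves}, J. Fluid Mech. 44 (1970).

\bibitem[W1]{W1} N. Wickramasekera, \emph{A regularity and compactness theory for immersed stable minimal hypersurfaces of multiplicity at most 2}, J. Differential Geom. 80 (2008).

\bibitem[W2]{W2} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

\end{thebibliography}

\end{document}
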